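# The length of local cohomology modulo $p$ for arbitrary singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bitoun computed the $D$-module length of $H^1_f(R)$ modulo large primes when $f$ has an isolated singularity. We compute the $D$-module and unit $F$-module lengths of every local cohomology module $H^i_I(R)$ modulo large primes, with no hypothesis on the singularities. The $D$-module length is the stable rank of a semilinear operator on a finite-dimensional space defined by Hodge theory. We deduce the inequality between lengths in characteristics $p$ and $0$ that Bitoun asked for, and we determine exactly when reduction modulo $p$ preserves the length.

## 1. Introduction

Let $X=\operatorname{Spec}R$ be a smooth connected affine complex variety of dimension $n$. Let $I\subset R$ be a nonzero ideal, $Z=V(I)$, and $i\ge1$.

A statement holds **for general $k$** if there is a finitely generated subring $B\subset\mathbb C$, over which the data are defined, such that the statement holds after every base change $B\to k$ to an algebraic extension $k$ of some $\mathbb F_p$. This covers the residue fields of the closed points of $\operatorname{Spec}B$ and their algebraic closures. For data over $\mathbb Q$, it covers $\overline{\mathbb F}_p$ for almost all $p$.

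Put $M_k=H^i_{I_k}(R_k)$. We write $\ell_D$ for length over the ring $D$ of Grothendieck differential operators, and $\ell_{F^e}$ for length as a unit $F^e$-module.

### 1.1. Previous results

* Bitoun [Bi] treated an irreducible polynomial $f$ in $n\ge3$ variables with an isolated singularity. For general $k$, the $D$-module length of $H^1_f(R_k)$ is one plus the stable rank of Frobenius on the top coherent cohomology of the exceptional fibre of a resolution. He also computed the $F$-module length. For arbitrary $f$ he asked [Bi, Question 1(1)] whether, for general $k$,
$$\ell_D\big(H^1_f(R_k)\big)\le \ell_D(N_f),\qquad N_f:=D\cdot[1/f]\subset H^1_f(R).\tag{1}$$

* Katzman, Ma, Smirnov and Zhang [KMSZ] proved such a formula in every positive characteristic for $i=\operatorname{ht}I$, when the quotient ring is graded or complete, reduced and equidimensional, with an isolated non-$F$-rational point. They gave an upper bound when the non-$F$-rational locus is a curve, and the general bound $(\deg f+1)^n-1$. For $F$-pure quasi-Gorenstein rings they identified the $F$-module length with the number of special primes.

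* For isolated singularities, (1) follows from [Bi] and work of Mustață and Olano [MO], which extends that of Bitoun and Schedler [BS]. The example $x^4+y^4+z^4+xy^2z^2$ of [MO] shows that (1) can be strict for all general $k$.

* For non-isolated singularities, Dirks and Witaszek [DW] gave Hodge-theoretic conditions under which the modules $M_k$ vanish for $i>\operatorname{ht}I$, and under which the remaining one is the intersection homology module.

The preprint [Fr] is on a related subject. Its text was not available to me, so I make no comparison with it.

### 1.2. New results

We use the right $D$-module $M=H^i_I(\omega_R)$, which has the same length as $H^i_I(R)$. It underlies a mixed Hodge module [S2, MP] with weight filtration $W$. We index Hodge filtrations so that $F_{-1}\omega=0$ and $F_0\omega=\omega$ on smooth varieties. Then $F_{-1}M=0$. Define
$$\lambda=\sum_w\ell_D\big(F_0\operatorname{gr}^W_wM\cdot D\big).$$

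The modules in this sum are semisimple. Write their isotypic components as $S_\alpha\otimes H_\alpha$ for $\alpha\in\Lambda$, with $S_\alpha$ simple and $H_\alpha$ a vector space. An index $\alpha$ thus records a weight and a simple module. The $\Lambda$-graded space $H=\bigoplus H_\alpha$ has dimension $\lambda$. By Lemma 1 below,
$$F_0\operatorname{gr}^WM=\bigoplus_{\alpha\in\Lambda}G_\alpha\otimes H_\alpha\tag{2}$$
for nonzero finitely generated $R$-submodules $G_\alpha\subset S_\alpha$. We call these summands *blocks*. A log resolution equips the reduction of (2) with a Cartier operator $\kappa$ that preserves weights (see §4).

**Theorem A.** *For general $k$ the following hold.*

1. *There are a subset $\Lambda'\subset\Lambda$, an injection $\sigma:\Lambda'\to\Lambda$, and nonzero $p^{-1}$-linear maps*
$$\kappa_\alpha:G_{\alpha,k}\to G_{\sigma\alpha,k},\qquad \phi_\alpha:H_{\alpha,k}\to H_{\sigma\alpha,k}\qquad(\alpha\in\Lambda'),$$
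*such that $\kappa=\kappa_\alpha\otimes\phi_\alpha$ on the blocks $\alpha\in\Lambda'$ and $\kappa=0$ on the other blocks.*

2. *Let $\phi$ be the operator on $H_k$ given by the $\phi_\alpha$, and by zero for $\alpha\notin\Lambda'$. Then*
$$\ell_D\big(H^i_{I_k}(R_k)\big)=\dim_k\bigcap_{j\ge0}\phi^j(H_k).$$

3. *For every $e\ge1$, $\ell_{F^e}(M_k)$ is the maximal length of a chain of graded subspaces $H'\subset H_k$ with $\phi^e(H')=H'$.*

Part 1 determines each $\phi_\alpha$ up to a nonzero scalar, and these scalars do not affect parts 2 and 3. In Bitoun's situation, $H$ consists of a line for the hypersurface itself and a part at the singular point, on which $\phi$ is just $\kappa$.

The *weak ordinarity conjecture* [MS, Conjecture 1.1] says that, for every model of a smooth connected projective variety $P$, Frobenius is bijective on $H^{\dim P}(P_k,\mathcal O)$ at a dense set of closed points of the base.

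**Theorem B.**

1. *For general $k$ we have $\ell_D(M_k)\le\lambda\le\ell_D(F_0M\cdot D)$. In particular, (1) holds for every nonconstant polynomial $f$.*

2. *The weak ordinarity conjecture is equivalent to the following statement: for all $(R,I,i)$ and all sufficiently large $B$, the equality $\ell_D(M_k)=\lambda$ holds at a dense set of closed points of $\operatorname{Spec}B$.*

The unconditional results of [DW] correspond to the cases in which $\lambda$ is zero or is the number of components of $Z$.

**Theorem C.** *If $\operatorname{gr}^W_wM$ is generated by $F_0$ as a $D$-module, then $\phi$ is bijective on the weight $w$ part of $H_k$ for general $k$. Consequently:*

* *if $\operatorname{gr}^WM$ is generated by $F_0$, then $\ell_D(M_k)=\ell_D(M)$ for general $k$;*
* *otherwise $\ell_D(M_k)<\ell_D(M)$ for general $k$.*

Theorems A, B(1) and C use no conjecture. We give no effective bound on the excluded primes.

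The main difficulty is that a simple module with positive-dimensional support might split modulo $p$, or acquire new composition factors along a non-ordinary locus that varies with $p$. We exclude both by combining a degree bound with the Jacobson density theorem. The factorization in Theorem A(1) comes from the global invariant cycle theorem and crystalline Frobenius.

## 2. Preliminaries

### 2.1. Spreading out

We enlarge $B$ finitely many times without comment, and take it smooth over $\mathbb Z[1/2]$. By generic freeness, finitely many given higher direct images of coherent sheaves under projective maps commute with base change to general $k$. So do the kernels, images and cokernels of finitely many given maps between them, and so does the de Rham hypercohomology of the projective varieties used below.

For non-proper varieties we only use that hypercohomology commutes with the direct limit over $B$. Hence finitely many identities between classes over $\mathbb C$ hold over some $B$, and therefore over general $k$.

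### 2.2. The lowest Hodge piece

We use the following results of Saito [S1, S2]. The functor $F_0$ is exact on mixed Hodge modules. If $g$ is projective and $F_{-1}\mathcal N=0$, then
$$F_{-1}\mathcal H^qg_+\mathcal N=0,\qquad F_0\mathcal H^qg_+\mathcal N=R^qg_*F_0\mathcal N,$$
compatibly with long exact sequences. If $\mathcal N$ is pure and polarizable, so is $\mathcal H^qg_+\mathcal N$. The weight spectral sequence of $g_+\mathcal N$ degenerates at $E_2$.

**Lemma 1.** *Let $N$ be a polarizable pure Hodge module on $X$ with $F_{-1}N=0$. Let $F_0N\cdot D=\bigoplus S_\alpha\otimes H_\alpha$ be the isotypic decomposition. Then $F_0N=\bigoplus G_\alpha\otimes H_\alpha$ for nonzero finitely generated $R$-submodules $G_\alpha\subset S_\alpha$. For each Hodge submodule $N'\subset N$ there are subspaces $H'_\alpha\subset H_\alpha$ with $F_0N'=\bigoplus G_\alpha\otimes H'_\alpha$.*

*Proof.* We may assume that $N$ has strict support $\Sigma$. Choose $c\in R$ such that $\Sigma^\circ=\Sigma\cap\{c\ne0\}$ is smooth and nonempty, and $N$ is given there by a variation of Hodge structure $V$. On this open set $F_0N=\omega_{\Sigma^\circ}\otimes F^dV$, where $F^{d+1}V=0$.

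By Deligne [D3, Proposition 1.13], $V=\bigoplus V_\beta\otimes L_\beta$ as complex variations. Here the $V_\beta$ have irreducible, pairwise non-isomorphic local systems, and the $L_\beta$ are constant complex Hodge structures. Shift the filtrations so that $F^dV_\beta\ne0=F^{d+1}V_\beta$. Then $F^1L_\beta=0$, and
$$F^dV=\bigoplus_\beta F^dV_\beta\otimes H_\beta,\qquad H_\beta:=F^0L_\beta.\tag{3}$$
Taking minimal extensions gives $N=\bigoplus S_\beta\otimes L_\beta$, with the $S_\beta$ simple and pairwise non-isomorphic.

Let $N^{<0}$ consist of the $v\in N$ such that $v\otimes1$ lies in the part of index $<0$ of the Kashiwara–Malgrange filtration for the graph embedding of $c$. By [S1, 3.2.2–3.2.3], $F_0N$ consists of the elements of $N^{<0}$ that lie in $F_0$ over $\{c\neq0\}$. The Kashiwara–Malgrange filtration commutes with direct sums, so $N^{<0}=\bigoplus S_\beta^{<0}\otimes L_\beta$.

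Together with (3), this gives $F_0N=\bigoplus G_\beta\otimes H_\beta$, where $G_\beta$ consists of the elements of $S_\beta^{<0}$ that restrict into $\omega_{\Sigma^\circ}\otimes F^dV_\beta$. Discarding the indices with $H_\beta=0$ proves the first assertion.

For the second, $F_0N'=F_0N\cap N'$, and every $D$-submodule of $\bigoplus S_\alpha\otimes H_\alpha$ has the form $\bigoplus S_\alpha\otimes H'_\alpha$. ∎

### 2.3. Cartier modules

A Cartier module is an $R_k$-module $G$ with an additive map $\kappa$ satisfying $\kappa(r^pv)=r\kappa(v)$. For finitely generated $G$, let $\mathcal P_e(G)$ be the poset of submodules $J$ with $\kappa^e(J)=J$. Let $\ell_e(G)$ be its length. We use two known facts.

**(C1)** (Blickle–Böckle [BB], applied to $\kappa^e$.) The poset $\mathcal P_e(G)$ is the lattice of subobjects of $(G,\kappa^e)$ in the category of finitely generated Cartier modules modulo nilpotent ones. This category is equivalent to that of finitely generated unit $F^e$-modules, through
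$$\mathcal U(G)=\omega^{-1}\otimes\varinjlim_j(\mathrm{Fr}^j)^!G.$$
Thus $\ell_e(G)=\ell_{F^e}(\mathcal U(G))$, and $\ell_e$ is additive in short exact sequences.

Since $\mathrm{Fr}_*R_k$ is finite projective, $\mathcal U$ is exact on all Cartier modules and kills unions of nilpotent ones. It sends $H^i_{I_k}(\omega_{R_k})$ to $M_k$.

**(C2)** (Blickle [Bl, Theorem 1.1].) Over an algebraically closed field, a finitely generated unit $F$-module satisfies $\ell_D=\max_e\ell_{F^e}$.

## 3. Direct images of canonical sheaves

Let $g:T\to X$ be projective, with $T$ smooth of pure dimension $t$. Put
$$N=\mathcal H^qg_+\omega_T,\qquad G=F_0N=H^q(T,\omega_T)=\bigoplus G_\alpha\otimes H_\alpha.$$
In this section $H=\bigoplus H_\alpha$ refers to this decomposition. For general $k$, the module $G_k=H^q(T_k,\omega_{T_k})$ carries the Cartier operator $\kappa$ of $T_k$.

Call a semilinear operator on a direct sum of tensor products *decomposable* if it has the form described in Theorem A(1). We use the same word for $p$-linear operators.

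### 3.1. Factorization of the Cartier operator

**Proposition 2.** *For general $k$, the operator $\kappa$ on $G_k$ is decomposable.*

*Proof.* **Step 1: reduction to a smooth family.** Group the components of $T$ by their image $\Sigma$. By Kollár's theorem [Ko, Theorem 2.1], the summand of $G$ coming from one group is torsion-free on $\Sigma$. So its simple modules $S_\alpha$ have support $\Sigma$, and different groups give different blocks. We may therefore assume that every component of $T$ has image $\Sigma$, and that $G\neq0$.

Choose $\Sigma^\circ=\Sigma\cap\{c\ne0\}=\operatorname{Spec}O$ smooth and nonempty, such that $T^\circ\to\Sigma^\circ$ is smooth of relative dimension $d$. The variation in Lemma 1 is then $V=H^{d+q}_{dR}(T^\circ/\Sigma^\circ)$. Its decomposition is algebraic because the connection is regular. Shrink $\Sigma^\circ$ so that the $V_\beta$ are free.

The element $c$ is a nonzerodivisor on $G$, hence on $G_k$ for general $k$. So it suffices to prove decomposability over $\Sigma^\circ_k$. Indeed, the resulting $\kappa_\alpha$ map $G_{\alpha,k}$ into $G_{\sigma\alpha,k}$, because $\kappa(G_k)\subset G_k$ and $\phi_\alpha\ne0$.

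**Step 2: duality.** Put
$$j=d-q,\qquad \mathcal V=H^j_{dR}(T^\circ/\Sigma^\circ),\qquad Q=H^j(T^\circ,\mathcal O).$$
The surjection $\mathcal V\to Q$ is dual to the inclusion $F^dV\subset V$. By (3), it is the direct sum of the tensor products of surjections
$$V_\beta^\vee\otimes L_\beta^\vee\longrightarrow(F^dV_\beta)^\vee\otimes H_\beta^\vee.\tag{4}$$
Relative duality identifies $G_k[1/c]$ with $\operatorname{Hom}_{O_k}(Q_k,\omega_{O_k})$. Compatibility of trace maps gives
$$(\kappa v)(y)=\kappa_{\Sigma^\circ}\big(v(\mathrm{Fr}\,y)\big),\qquad y\in Q_k.\tag{5}$$
Hence $\kappa$ is decomposable if Frobenius on $Q_k$ is. By splitting each of the two surjections in (4), we see that it suffices to show that Frobenius on $\mathcal V_k$ is decomposable.

**Step 3: flat tensors.** Choose a basis of $\mathcal V$ adapted to $\bigoplus V_\beta^\vee\otimes L_\beta^\vee$. The flat endomorphisms of $\mathcal V$ form the algebra of constant matrices
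$$\mathcal E=\prod_\beta 1\otimes\operatorname{End}(L_\beta^\vee).$$
Regard sections of $\mathcal V\otimes\mathcal V$ as square matrices. A polarization gives an invertible flat section $s$, and the space of all flat sections is $\mathcal Es$.

Let $P$ be a smooth projective compactification of $T^\circ\times_{\Sigma^\circ}T^\circ$. Restriction followed by the Künneth projection gives
$$H^{2j}_{dR}(P)\longrightarrow\mathcal V\otimes\mathcal V.\tag{6}$$
By the global invariant cycle theorem [D1, Théorème 4.1.1], the image of (6) is the whole space $\mathcal Es$ of flat sections. We may assume that this also holds over $B$.

**Step 4: crystalline Frobenius.** As $B$ is smooth over $\mathbb Z$, the map $B\to k$ lifts to the Witt ring $\mathbb W$ of $k$. Put $\mathbb K=\mathbb W[1/p]$. Let $\widehat O$ be the $p$-adic completion of $O_B\otimes_B\mathbb W$. Choose a Frobenius lift $\gamma$ on $\widehat O$ extending that of $\mathbb W$.

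The module $\mathcal V_B\otimes\widehat O$ is $H^j_{\rm crys}(T^\circ_k/\widehat O)$ [BO1, §7]. Its Frobenius has the form $y\mapsto\Pi\gamma(y)$, where $\Pi$ is a matrix over $\widehat O$ that is invertible over $\widehat O[1/p]$ [BO2, Theorem 1.3]. It reduces to Frobenius on $\mathcal V_k$.

The source of (6) becomes $H^{2j}_{\rm crys}(P_k/\mathbb W)$, and (6) commutes with Frobenius by functoriality. Therefore $\mathcal E_{\mathbb K}s$ is stable under $x\mapsto\Pi\gamma(x)\Pi^{\mathsf T}$.

Write $\Pi\gamma(s)\Pi^{\mathsf T}=a_0s$. Then $a_0$ is an invertible element of $\mathcal E_{\mathbb K}$. For $a\in\mathcal E_{\mathbb K}$, write $\Pi\gamma(as)\Pi^{\mathsf T}=a's$ with $a'\in\mathcal E_{\mathbb K}$. Dividing these equations gives
$$\Pi\gamma(a)\Pi^{-1}=a'a_0^{-1}\in\mathcal E_{\mathbb K}.$$
Since $\gamma(\mathcal E_{\mathbb K})=\mathcal E_{\mathbb K}$, conjugation by $\Pi$ is a $\mathbb K$-algebra automorphism of $\mathcal E_{\mathbb K}$. It permutes the simple factors by some permutation $\tau$. By Skolem–Noether, it is induced by isomorphisms $\psi_\beta:L^\vee_{\beta,\mathbb K}\to L^\vee_{\tau\beta,\mathbb K}$.

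Thus $\Pi$ maps block $\beta$ to block $\tau\beta$, and there $(1\otimes\psi_\beta^{-1})\Pi$ commutes with $\operatorname{End}(L^\vee_{\beta,\mathbb K})$. Hence $\Pi=\Pi_\beta\otimes\psi_\beta$ on block $\beta$.

Rescale so that $\psi_\beta$ has entries in $\mathbb W$, one of which is a unit. Then $\Pi_\beta$ has entries in $\widehat O$, because $\Pi$ does. Reducing modulo $p$ proves the proposition. ∎

We obtain an operator $\phi$ on $H_k$, as in Theorem A.

### 3.2. A degree bound

Embed $X$ as a closed subvariety of $\mathbb A^m$, with coordinates $x_1,\dots,x_m$. Extend $g$ to $\bar g:\overline T\to\mathbb P^m$, where $\overline T$ is a smooth projective compactification of $T$. Let $T_\infty$ be the pullback of the hyperplane at infinity, so that $T=\overline T\setminus T_\infty$.

Let $G^{\le a}$ be the image of $H^q(\overline T,\omega(aT_\infty))$ in $G$, and define $G_k^{\le a}$ in the same way. These finite-dimensional spaces exhaust $G$ and $G_k$, and
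$$x_jG_k^{\le a}\subset G_k^{\le a+1},\qquad\kappa(G_k^{\le pa})\subset G_k^{\le a}.$$
A submodule $J\subset G_k$ has *level $\le a$* if it is generated by $J\cap G_k^{\le a}$. The following contraction argument goes back to Anderson [An].

**Lemma 3.** *Let $a\ge m+1$. If $J$ has level $\le a$, so does $\kappa(J)$. Every $J\in\mathcal P_e(G_k)$ has level $\le m+1$.*

*Proof.* If $J$ is generated by elements $v\in G_k^{\le a}$, then $\kappa(J)$ is generated by the $\kappa(x^\mu v)$ with $0\le\mu_j<p$. So $\kappa(J)$ has level at most
$$\Big\lceil\frac{a+m(p-1)}p\Big\rceil=m+\Big\lceil\frac{a-m}p\Big\rceil.$$
This is at most $a$ for $a\ge m+1$, and less than $a$ for $a\geq m+2$. Every submodule has some finite level, so iterating proves the second assertion. ∎

Fix $a\ge m+1$ such that, for every $\alpha$, the space $G^{\le a}$ contains $v\otimes H_\alpha$ for all $v$ in a finite generating set of $G_\alpha$. For a graded subspace $H'\subset H_k$, put
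$$G(H')=\bigoplus G_{\alpha,k}\otimes H'_\alpha.$$
For general $k$, all these modules have level $\le a$. For a submodule $J\subset G_k$, let $\langle J\rangle$ be the smallest graded subspace $H'$ with $J\subset G(H')$.

### 3.3. Classification of Cartier submodules

**Lemma 4.** *For general $k$, every submodule $J\subset G_k$ of level $\le a$ satisfies $\kappa(J)=\kappa\big(G(\langle J\rangle)\big)$.*

*Proof.* By Kashiwara's equivalence, regard $N$ and the $S_\alpha$ as right modules over the Weyl algebra $A$ of $\mathbb A^m$. Then
$$N=\mathbb H^{t+q}\big(T,\Omega_T^\bullet\otimes_{\mathbb C[x]}A\big),$$
where the differential is $\eta\otimes P\mapsto d\eta\otimes P+\sum dx_j\wedge\eta\otimes\partial_jP$. The inclusion $G\subset N$ is induced by $\eta\mapsto\eta\otimes1$ on top forms. The same formulas define modules $N_B$ and $N_k$ over the Weyl algebras $A_B$ and $A_k$ (without divided powers), together with a map $G_k\to N_k$.

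The rule $\eta\otimes P\mapsto P(1)\eta$ is a map of complexes to $\Omega^\bullet_{T_k}$. The Cartier operator kills exact top forms, so it defines a map of complexes of abelian sheaves $\Omega^\bullet_{T_k}\to\omega_{T_k}[-t]$. The composite induces an additive map $N_k\to G_k$ that sends $vP$ to $\kappa(P(1)v)$, for $v\in G_k$ and $P\in A_k$. Applying this map after multiplication by $r\in k[x]$, we obtain for $v,v'\in G_k$:
$$v'=vP\text{ in }N_k\quad\Longrightarrow\quad\kappa(rv')=\kappa\big(P(r)v\big)\text{ for all }r\in k[x].\tag{7}$$

Choose finite-dimensional spaces $U_\alpha\subset G_\alpha$ that generate $G_\alpha$ and satisfy $G^{\le a}\subset\bigoplus U_\alpha\otimes H_\alpha$. Let $(u_{\alpha j})_j$ be a basis of $U_\alpha$.

The $S_\alpha$ are pairwise non-isomorphic simple $A$-modules with endomorphism ring $\mathbb C$. By the Jacobson density theorem there are $P_{\alpha jl}\in A$ with
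$$u_{\beta j'}P_{\alpha jl}=\delta_{\alpha\beta}\,\delta_{jj'}\,u_{\alpha l}.$$
Tensoring with bases of the $H_\beta$ gives finitely many identities in $N$. For general $k$ they hold in $N_k$, and also $G_k^{\le a}\subset\bigoplus U_{\alpha,k}\otimes H_{\alpha,k}$. These conditions on $k$ do not depend on $J$.

Let $v=\sum u_{\alpha j}\otimes h_{\alpha j}\in J\cap G_k^{\le a}$. Then $vP_{\alpha jl}=u_{\alpha l}\otimes h_{\alpha j}$ in $N_k$ for all $l$. By (7),
$$\kappa(G_{\alpha,k}\otimes h_{\alpha j})\subset\kappa(J).$$
Let $H'$ be the span of all the $h_{\alpha j}$ as $v$ varies. Then $\kappa(G(H'))\subset\kappa(J)$. Since these $v$ generate $J$, we also have $J\subset G(\langle J\rangle)\subset G(H')$. Applying $\kappa$ proves the lemma. ∎

Let $\mathcal P_e(H_k)$ be the poset of graded subspaces $H'$ with $\phi^e(H')=H'$, and let $\ell_e(H_k)$ be its length.

**Proposition 5.** *For general $k$ and every $e\geq1$, the maps*
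$$J\mapsto\langle J\rangle,\qquad H'\mapsto\kappa^e(G(H'))$$
*are inverse isomorphisms between $\mathcal P_e(G_k)$ and $\mathcal P_e(H_k)$.*

*If $G(H'')\subset G(H')$ are $\kappa$-stable, then $H''$ and $H'$ are $\phi$-stable, and*
$$\ell_e\big(G(H')/G(H'')\big)=\ell_e(H'/H'').$$

*Proof.* Since the $\kappa_\alpha$ are nonzero, Proposition 2 gives
$$\langle\kappa(G(H'))\rangle=\phi(H')\tag{8}$$
for every graded $H'$. By Lemmas 3 and 4, every $J$ of level $\le a$ therefore satisfies
$$\langle\kappa^eJ\rangle=\phi^e\langle J\rangle,\qquad \kappa^eJ=\kappa^eG(\langle J\rangle).\tag{9}$$

If $J\in\mathcal P_e(G_k)$, then $J$ has level $\le a$ by Lemma 3. So (9) shows that $\langle J\rangle\in\mathcal P_e(H_k)$ and $J=\kappa^eG(\langle J\rangle)$.

Conversely, let $H'\in\mathcal P_e(H_k)$ and put $J=\kappa^eG(H')$. Both $G(H')$ and $J$ have level $\le a$. So (9) gives first $\langle J\rangle=H'$, and then $\kappa^eJ=J$. Both maps preserve inclusions, which proves the first assertion.

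If $G(H')$ is $\kappa$-stable, then $H'$ is $\phi$-stable by (8), and the isomorphism restricts to $\mathcal P_e(G(H'))\cong\mathcal P_e(H')$. The same holds for $H''$.

It remains to see that $\ell_e$ is additive on both sides. For Cartier modules this is (C1). For graded spaces, the stable part $H_k^{\rm st}=\bigcap_j\phi^j(H_k)$ is an exact functor by the Fitting decomposition. The number $\ell_e(H_k)$ is the length of $H_k^{\rm st}$ as a module over the operators $k$, $\phi^e$ and the projections to the graded pieces, so it is additive. ∎

## 4. Proof of Theorem A

The use of a log resolution to compare Hodge theory with Frobenius follows [MS] and [BST].

Let $\pi:Y\to X$ be a projective log resolution of $Z$ that is an isomorphism over $X\setminus Z$. Let $E=\pi^{-1}(Z)_{\rm red}$. Let $g_r:E^{(r)}\to X$ be the disjoint union of the $r$-fold intersections of components of $E$, with $E^{(0)}=Y$. Put
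$$q=i-1,\qquad\mathcal K=\omega_Y(*E),\qquad\mathcal K_r=W_{n+r}\mathcal K,\qquad K_r^\bullet=W_r\Omega_Y^\bullet(\log E).$$
Then $F_0\mathcal K_r=K_r^n$. Residues identify $\mathcal K_r/\mathcal K_{r-1}$ with the $D$-module direct image of $\omega_{E^{(r)}}$, and $K_r^n/K^n_{r-1}$ with its sheaf direct image.

**Characteristic zero.** Let
$$\widetilde M=\mathcal H^q\pi_+\mathcal K=H^q(X\setminus Z,\omega_X).$$
The image $\widetilde M_r$ of $\mathcal H^q\pi_+\mathcal K_r$ in $\widetilde M$ is $W_{n+q+r}\widetilde M$. The complex $\pi_+\omega_Y$ is the direct sum of $\omega_X$ and a complex supported on $Z$, and the latter maps to zero in $\pi_+\mathcal K$. So $\widetilde M_0$ is $\omega_R$ for $q=0$ and is zero otherwise. In both cases $M=\widetilde M/\widetilde M_0$.

Put $N^{r,q}=\mathcal H^qg_{r+}\omega_{E^{(r)}}$. By degeneration of the weight spectral sequence, $\widetilde M_r/\widetilde M_{r-1}$ is the middle cohomology of the complex of pure Hodge modules (Tate twists omitted)
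$$N^{r+1,q-1}\to N^{r,q}\to N^{r-1,q+1}.$$

Now apply $F_0$. We have $\widetilde G:=F_0\widetilde M=H^q(Y,\omega_Y(E))$, and $\widetilde G_r:=F_0\widetilde M_r$ is the image of $H^q(Y,K^n_r)$. The spectral sequence of the filtered sheaf $\omega_Y(E)$ degenerates at $E_2$. It identifies $\widetilde G_r/\widetilde G_{r-1}$ with the middle cohomology of
$$H^{q-1}(E^{(r+1)},\omega)\to H^q(E^{(r)},\omega)\to H^{q+1}(E^{(r-1)},\omega).\tag{10}$$
By Lemma 1, the image and kernel in the middle of (10) have the form $\bigoplus G_\alpha\otimes H''_\alpha$ and $\bigoplus G_\alpha\otimes H'_\alpha$. For $r\ge1$, the quotient $H'/H''$ is the weight $n+q+r$ part of the space $H$ of §1.2.

**Reduction modulo $p$.** The coherent spectral sequence commutes with base change to general $k$. The Cartier operator preserves the sheaves $K_r^n$ and commutes with residues. So over $k$ it is a spectral sequence of Cartier modules. This defines $\kappa$ on the reduction of (2).

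Apply Propositions 2 and 5 to $T=E^{(r)}$. The factorization of $\kappa$ passes to the subquotient $G(H'_k)/G(H''_k)$, which proves part 1. Summing over $r\ge1$ gives
$$\ell_e(\widetilde G_k/\widetilde G_{0,k})=\ell_e(H_k).$$

On $Y_k$ we have $\kappa^j(\omega(bE))\subset\omega(\lceil b/p^j\rceil E)$. So $\omega(*E)/\omega(E)$ is a union of nilpotent Cartier modules. The same then holds for the kernel and cokernel of $\widetilde G_k\to H^q(X_k\setminus Z_k,\omega)$, and hence for those of
$$\widetilde G_k/\widetilde G_{0,k}\to H^i_{I_k}(\omega_{R_k}).$$
Thus $\mathcal U(\widetilde G_k/\widetilde G_{0,k})=M_k$. By (C1), $\ell_{F^e}(M_k)=\ell_e(H_k)$, which is part 3.

For part 2, note that $\ell_e(H_k)\le\dim H_k^{\rm st}$ for all $e$. The image $k_0$ of $B$ in $k$ is a finite field, and we may take $\phi$ to be defined over $k_0$. It permutes the finite set $H_{k_0}^{\rm st}$, so some power $\phi^e$ is the identity on it. For this $e$, a complete flag of graded subspaces of $H^{\rm st}_{k_0}$ shows that $\ell_e(H_k)=\dim H_k^{\rm st}$. Therefore
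$$\dim H_k^{\rm st}=\ell_{F^e}(M_k)\le\ell_D(M_k)\le\ell_D(M_{\bar k})=\max_{e'}\ell_{F^{e'}}(M_{\bar k})\le\dim H_k^{\rm st}.$$
The first inequality holds because unit submodules are $D$-submodules. The second follows from faithful flatness, and the following equality is (C2). This proves part 2. ∎

## 5. Proof of Theorem B

**Part 1.** Theorem A gives $\ell_D(M_k)\le\dim H=\lambda$. Give $F_0M\cdot D$ the filtration induced by $W$. Its $w$-th graded piece contains $F_0\operatorname{gr}^W_wM\cdot D$, so $\lambda\le\ell_D(F_0M\cdot D)$.

Now let $I=(f)$ and $i=1$. Since $E\le\pi^*\operatorname{div}f$, we have $H^0(Y,\omega_Y(E))\subset f^{-1}\omega_R$. So $F_0M\cdot D$ corresponds to a submodule of $N_f$, which proves (1).

**Part 2.** Assume the weak ordinarity conjecture. It gives a dense set of closed points at which Frobenius is bijective on all the groups $H^j(P_k,\mathcal O)$, for any finite list of smooth projective varieties $P$ (see [MS]). To see this, take each $P$ connected. For $1\le j\le\dim P$, the group $H^j(P,\mathcal O)$ injects into $H^j(P_j,\mathcal O)$, where $P_j$ is a smooth $j$-dimensional linear section. Now apply the conjecture to the product of those $P_j$ for which this group is nonzero.

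For each $E^{(r)}$, and each family $T^\circ\to\Sigma^\circ$ arising in the proof of Proposition 2, put one closed fibre on the list. At the resulting closed points, the linearized Frobenius of $Q_k$ is invertible near the chosen point of $\Sigma^\circ_k$. By (5), $\kappa$ is surjective there.

The image of $\kappa$ lies in $G(\phi H_k)$, and every $G_{\alpha,k}$ is nonzero at that point. So $\phi$ is bijective on the multiplicity spaces of $N^{r,q}$, and hence on their $\phi$-stable subquotients. Theorem A gives $\ell_D(M_k)=\lambda$.

Conversely, let $P\subset\mathbb P^{n-1}$ be smooth and connected, of dimension $d\ge1$ and codimension $s\ge1$. Let $Z\subset\mathbb A^n$ be its cone, and take $i=s$. Blow up the origin, and then the strict transform $\widetilde Z$ of $Z$. Then $E=E_1+E_2$, where $E_1$ is a rational projective variety of dimension $s+d$. The varieties $E_2$ and $E_1\cap E_2$ are $\mathbb P^{s-1}$-bundles over $\widetilde Z$ and $P$ respectively.

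We have $H^j(E_1,\omega)=0$ for $j\le s$. Also $H^j(\widetilde Z,\omega)=H^j(Y,\omega)=0$ for $j>0$, by Grauert–Riemenschneider vanishing. So (10) gives
$$F_0\operatorname{gr}^WM=H^0(\widetilde Z,\omega)\oplus H^0(P,\omega_P),$$
with the usual Cartier operators after reduction.

The first summand is torsion-free of rank one on $Z$. It contributes a line to $H$, on which $\phi\ne0$. The second summand is supported at the origin and is its own multiplicity space. By Serre duality,
$$\lambda=1+h^d(P,\mathcal O),\qquad \ell_D(M_k)=1+\dim H^d(P_k,\mathcal O)^{\rm st}.$$
Equality on a dense set of closed points is the weak ordinarity conjecture for $P$. ∎

## 6. Proof of Theorem C

The two consequences follow from the first assertion and Theorem A, because $\lambda=\ell_D(M)$ exactly when $F_0$ generates $\operatorname{gr}^WM$.

For the first assertion, keep the notation of §4 and write $w=n+q+r$ with $r\geq1$. The hypothesis says
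$$\widetilde M_r=\widetilde M_{r-1}+\widetilde G_r\cdot D.\tag{11}$$
We use a cyclic cover, in the manner of Esnault and Viehweg [EV].

Extend $\pi$ to a map $\bar\pi:\overline Y\to\overline X$ of smooth projective varieties such that the closure $\overline E$ of $E$ has simple normal crossings. Define $\mathcal K_r$ and $K_r^\bullet$ on $\overline Y$ using $\overline E$. Choose a very ample line bundle $\mathcal L$ on $\overline X$ such that $H^q(\overline Y,K_r^n\otimes\bar\pi^*\mathcal L)$ generates $R^q\bar\pi_*K_r^n\otimes\mathcal L$.

Let $\Delta\in|\mathcal L^2|$ be general. Then:

* $\Delta$ is smooth and transversal to a Whitney stratification adapted to $\bar\pi_+\mathcal K_r$;
* $\bar\pi^*\Delta$ is smooth and transversal to the strata of $\overline E$;
* $\Delta$ contains the support of no $G_\alpha$.

Let $X'\to\overline X$ be the associated double cover branched along $\Delta$. Let $\pi':Y'\to X'$ be the base change of $\bar\pi$. Define $\mathcal K'_r$ and $K'^\bullet_r$ on $Y'$ using the preimage of $\overline E$. A superscript $-$ denotes the anti-invariant part for the covering involution.

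Let $X^\circ\subset X'$ and $Y^\circ\subset Y'$ be the preimages of $X\setminus\Delta$. Then $X^\circ$ is affine and étale over $X$. A superscript $\circ$ on a module denotes pullback to $X^\circ$.

**Step 1.** *For general $k$, the Cartier operator gives a surjection*
$$\kappa:\mathbb H^{n+q}(Y'_k,K'^\bullet_r)^-\longrightarrow H^q(Y'_k,K'^n_r)^-=H^q(\overline Y_k,K_r^n\otimes\bar\pi^*\mathcal L).\tag{12}$$

Over $\mathbb C$, the complex $K'^\bullet_r$ is a step of the weight filtration of a cohomological mixed Hodge complex. So its Hodge spectral sequence degenerates [D2, 8.1.9]. Thus, for general $k$ and all $b$,
$$\dim\mathbb H^b(Y'_k,K'^\bullet_r)=\sum_j\dim H^{b-j}(Y'_k,K'^j_r).$$

The Cartier isomorphism gives $\mathcal H^j(\mathrm{Fr}_*K'^\bullet_r)\cong K'^j_r$. Indeed, by étale localization it suffices to check this for the divisor $y_1\cdots y_s=0$ in affine space. There the complex is spanned by the logarithmic forms $y^\nu\,d\log y_J$ with $\#\{j\in J:\nu_j=0\}\le r$. If $p\nmid\nu_j$, contraction with $y_j\partial_j$ shows that the part of multidegree $\nu$ is acyclic. On the remaining part the differential vanishes, and $\nu\mapsto\nu/p$ gives the isomorphism.

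The dimension formula now forces the conjugate spectral sequence to degenerate. So its edge map $\kappa$ is surjective. It commutes with the involution and $p$ is odd, which proves Step 1.

**Step 2.** *Over $\mathbb C$, the image of any $\xi\in\mathbb H^{n+q}(Y',K'^\bullet_r)^-$ in $\mathbb H^{n+q}(Y^\circ,\Omega^\bullet(\log E))$ can be written*
$$[\xi]=[\xi']+[v],\qquad\xi'\in\mathbb H^{n+q}(Y^\circ,K'^\bullet_{r-1}),\quad v\in H^q(Y^\circ,K'^n_r).\tag{13}$$

The natural map $K'^\bullet_r[n]\to\operatorname{DR}\mathcal K'_r$ is a quasi-isomorphism, as one checks on the graded pieces for $W$. For affine open $U\subset X'$, this gives a spectral sequence
$$E_2^{a,b}=\mathbb H^a\big(U,\operatorname{DR}\mathcal H^b\pi'_+\mathcal K'_r\big)\Longrightarrow\mathbb H^{n+a+b}(\pi'^{-1}U,K'^\bullet_r),$$
with $E_2^{a,b}=0$ for $a>0$. Its edge map gives
$$\epsilon:\Gamma(U,\mathcal H^q\pi'_+\mathcal K'_r)\to\mathbb H^{n+q}(\pi'^{-1}U,K'^\bullet_r).$$
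This map is functorial in $U$ and $r$. It kills $\mu\theta$ for every section $\mu$ and vector field $\theta$. On $F_0$ it is induced by the inclusion of top forms.

Take $U$ to be the preimage of the affine variety $\overline X\setminus\Delta$. The anti-invariant part of $E_2^{a,b}$ is
$$H^a(\overline X\setminus\Delta,\ \mathcal F^b\otimes\mathbb L).$$
Here $\mathcal F^b$ is the perverse sheaf of $\mathcal H^b\bar\pi_+\mathcal K_r$, and $\mathbb L$ is a rank one local system with monodromy $-1$ around $\Delta$.

By transversality and this nontrivial monodromy, the extension by zero of $\mathcal F^b\otimes\mathbb L$ across $\Delta$ equals its derived direct image. So its cohomology equals its compactly supported cohomology. By Artin vanishing, these groups vanish for $a\ne0$. Hence $\xi$ restricts to an element of the image of $\epsilon$ over $U$, and therefore also over $X^\circ$.

It follows that $[\xi]=\epsilon(\mu)$ for some $\mu\in\widetilde M_r^\circ$, where $\epsilon$ is now the edge map for the full logarithmic complex. By (11), $\mu$ is the sum of an element of $\widetilde M^\circ_{r-1}$, an element of $\widetilde G_r^\circ$, and elements of the form $\mu'\theta$. Applying $\epsilon$ gives (13).

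**Step 3.** Spread out (13) for a basis of the finite-dimensional space of classes $\xi$. For general $k$, these classes form a basis of the source of (12). Applying $\kappa$ to (13) shows that the image of each $\kappa(\xi)$ in $\widetilde G_k^\circ$ lies in the submodule
$$\widetilde G^\circ_{r-1,k}+\kappa(\widetilde G^\circ_{r,k}).$$
By Step 1 and the choice of $\mathcal L$, these images generate $\widetilde G^\circ_{r,k}$. So $\kappa$ is surjective on $(\widetilde G_r/\widetilde G_{r-1})^\circ_k$.

The image of a Cartier operator commutes with étale pullback. This image is therefore contained in $\bigoplus G^\circ_{\alpha,k}\otimes(\phi H_k)_\alpha$, where the sum is over the indices of weight $w$. Every $G^\circ_{\alpha,k}$ is nonzero, by the choice of $\Delta$. Hence $\phi$ is surjective, and so bijective, in weight $w$. ∎

## 7. Examples

Let $\Sigma$ be a smooth connected affine variety. Let $f\in\mathcal O(\Sigma)[x_1,\dots,x_m]$ be homogeneous of degree $d\ge m\ge3$, defining a smooth family of projective hypersurfaces. Then $\{f=0\}\subset\Sigma\times\mathbb A^m$ is singular along all of $\Sigma\times\{0\}$.

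Blowing up $\Sigma\times\{0\}$ shows that $\operatorname{gr}^WH^1_f$ has two pieces. One is the intersection homology module. The other is the primitive middle cohomology $V$ of the family, placed on $\Sigma\times\{0\}$. So $\lambda-1$ is the length of the flat subbundle of $V$ generated by the holomorphic top forms.

**Irreducible monodromy.** If $V$ is irreducible, as it is for the universal family, Theorem C gives $\ell_D(H^1_f(R_k))=2$ for all general $k$. For a single cone, by contrast, the length is one plus a stable Hasse–Witt rank. It can depend on $p$ and can be as large as $1+\binom{d-1}{m-1}$.

**Permuted blocks.** Let $f=t(x^7+y^7)+z^7$ with $t\in\mathbb G_m$. The holomorphic forms on the fibres are indexed by triples $(a,b,c)$ of positive integers with sum $7$. The monodromy character, and so the block, is determined by $c$.

Expanding $f^{p-1}$ shows that $\phi$ sends a triple to a nonzero multiple of the triple $p^{-1}(a,b,c)\bmod 7$ if the latter has sum $7$, and to zero otherwise. For $p\equiv4\pmod7$, the stable part is spanned by the six permutations of $(1,2,4)$. They form two $3$-cycles, each passing through three blocks.

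Theorem A gives $\ell_D=1+6=7$ and $\ell_F=1+2=3$. These agree with the values found in [KMSZ] for this polynomial on $\mathbb A^4$.
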